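\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Stab}{Stab}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmAR}{Theorem (Ailon--Rudnick)}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}


\begin{document}

\title{Large common divisors of $a^n-1$ and $b^n-1$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Silverman showed that the Bugeaud--Corvaja--Zannier bound for
$\gcd(a^n-1,b^n-1)$ fails for polynomials over a finite field. We determine
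the exponents for which it can fail. For $n$ prime to the characteristic $p$,
the degree of the gcd is $O(n^{3/4})$ unless $n$ is a rational multiple, of
small height, of some $p^e-1$. We prove corresponding results for torsion
points on plane curves and for arbitrary $S$-units, with constants independent
of $p$, and obtain an asymptotic formula for the nullity of the Lights Out game
on even square boards. Whether $3/4$ can always be lowered to $2/3$ is left
open.
\end{abstract}

\maketitle

\section*{Introduction}

Take two multiplicatively independent polynomials $a$ and $b$, raise them to
the $n$-th power, and subtract $1$. How large a factor can the two results
share? Over the complex numbers, they share almost nothing \cite{AR04}.

\begin{thmAR}
If $a,b\in\mathbb{C}[T]$ are nonconstant and multiplicatively independent,
then the degree of $\gcd(a^n-1,b^n-1)$ is bounded independently of $n$.
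\end{thmAR}

For multiplicatively independent positive integers, Bugeaud, Corvaja and
Zannier \cite{BCZ03} had proved that $\log\gcd(a^n-1,b^n-1)=o(n)$.

Over a finite field of characteristic $p$, even this weaker estimate is false.
Replacing $n$ by $pn$ raises the gcd to the $p$-th power, so one should assume
that $p\nmid n$. But this is not enough. If $a,b\in\F_q[T]$ and $n=q-1$, then
every element of $\F_q$ that is not a root of $ab$ is a common root of $a^n-1$
and $b^n-1$. Using the exponents $n=(q-1)/\gamma$, Silverman \cite{Si04}
obtained linear lower bounds in every residue class modulo every power of $p$.

\medskip

The main upper bound in characteristic $p$ is due to Corvaja and Zannier
\cite{CZ13}. It gives $\deg\gcd(a^n-1,b^n-1)\ll n^{2/3}+n^2/p$, and extends a
theorem of Garc\'{\i}a and Voloch \cite{GV88} (see also \cite{HBK00}) on the
equation $\xi+\eta=1$ in a subgroup of $\F_p^\times$. This bound is trivial
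once $n>p$, so over a fixed field it concerns only finitely many $n$. For the
particular equation $\xi+\eta=1$, sum-product estimates give a power saving in
all finite fields under a hypothesis on subfields \cite{Zh15}, and sumsets of
subgroups of arbitrary finite fields have recently been treated in
\cite{CCS26}. A finiteness theorem for $a$ and $b$ algebraically independent
over $\F_p$ is proved in \cite{GHT17}. To our knowledge, the following question
has remained open for general $a$ and $b$.

\medskip

\noindent{\bf Problem.} For which exponents $n$ does the
Bugeaud--Corvaja--Zannier estimate fail over a finite field? Are Silverman's
exponents, and their bounded multiples, the only ones prime to $p$?

\medskip

We show that they are, with a power saving (Corollary \ref{cor:poly}).

\medskip

{\em Let $a,b$ be nonconstant, multiplicatively independent polynomials over a
finite field of characteristic $p$. For every $n$ prime to $p$,
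$$\deg\gcd(a^n-1,b^n-1)\ll n^{3/4}+\max_{e\geq1}\frac{\gcd(n,p^e-1)^2}{p^e},$$
where the implied constant depends only on the degrees of $a$ and $b$.}

\medskip

This is a consequence of a theorem on the points of order dividing $n$ on an
arbitrary plane curve (Theorem \ref{thm:main}, Section \ref{sec:main}), in
which the numbers $p^e+1$ also appear. The second term cannot be improved: in
Section \ref{sec:exact} we show that for many curves it is the exact main term.
One of these curves governs the game Lights Out, and we obtain

\medskip

{\em For odd $n$, the nullity of Lights Out on the $(n-1)\times(n-1)$ board is
$$\max_{e\geq1,\ \pm}\frac{\gcd(n,2^e\pm1)^2}{2^{e+1}}+O(n^{3/4}).$$}

In Section \ref{sec:units} we replace $a^n$ and $b^n$ by arbitrary $S$-units
$u,v$ of a function field, which is the setting of \cite{CZ13}. With no
restriction on their degrees, we prove (Theorem \ref{thm:units})

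\medskip

{\em If $u$ and $v$ have degree at most $h$ and are not both $p$-th powers,
then $\deg\gcd(u-1,v-1)\ll h^{4/5}$, unless $u$ and $v$ are multiplicatively
dependent or arise, up to an isogeny, from a Frobenius construction
generalizing Silverman's.}

\medskip

The proofs start with Stepanov's auxiliary polynomial, as in \cite{HBK00}. In
small characteristic its specialization may vanish identically, and the work
consists in analyzing this case. (An identically vanishing specialization is
also exploited, for sumsets, in \cite{CCS26}.) We differentiate the resulting
relation and extract $p$-th roots. This kind of descent is familiar from unit
equations in characteristic $p$; see \cite{Vo98}. We run it with a weighted
height that is divided exactly by $p$ at each step, so that nothing is lost
however long the descent is. We reach the exponent $2/3$ of \cite{CZ13} only
for $n<p$, and we do not know whether it holds in Theorem \ref{thm:main} for
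all $n$.

\section{Basic notions and notation}

In all that follows, $k$ is an algebraically closed field of characteristic
$p>0$, and $\mu_n\subset k^\times$ is the group of $n$-th roots of unity. For
$z=(z_1,\ldots,z_r)$ and $m\in\Z^r$ we write $z^m=\prod z_i^{m_i}$. For
$j\in\Z$ we write $z^j=(z_1^j,\ldots,z_r^j)$. We put $\one=(1,1)$.

Let $X$ be a smooth irreducible projective curve of genus $g$ over $k$, let $K$
be its function field, and let $S$ be a finite set of points of $X$. Put
$\chi=2g+|S|$. An {\em $S$-unit} is an element of $K^\times$ with no zero or
pole outside $S$. The degree of $f\in K^\times$ is its number of poles, counted
with multiplicity. If $P$ is a tuple of elements of $K^\times$, then $h(P)$ is
the largest degree of its coordinates, and $\ord_xP$ is the vector of their
orders at $x$. For a pair $P$ of $S$-units with $h(P)\geq1$, we set
$$N(P)=\#\{x\in X\setminus S:\ P(x)=\one\}.$$
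Clearly $N(P)\leq h(P)$. The constants $c_1,c_2,c_3$ below depend only on $g$
and $|S|$.

By a {\em plane curve} we mean an irreducible closed curve
$V\subset(k^\times)^2$. Its {\em translates} are the curves $zV$, and
$\Stab(V)$ is the group of those $z$ for which $zV=V$. For $j\neq0$, the image
of $V$ under $z\mapsto z^j$ is a plane curve, denoted by $[j]V$. Let
$\delta(V)$ be the degree of the first coordinate as a function on $V$. It is
also the degree, in the second variable, of the equation of $V$, and it is
invariant under translation.

\begin{defi}
A plane curve is {\em special} if it is a translate of a subtorus. For a plane
curve $C$ and $n$ prime to $p$, we put $C[n]=C\cap\mu_n^2$. For $\eps=\pm1$, we
put
$$\rho_\eps(n)=\max_{q\in\{p,p^2,\ldots\}}\frac{\gcd(n,q-\eps)^2}{q}.$$
\end{defi}

For a nonzero integer $j$, let $j^*>0$ be its largest divisor prime to $p$.

\begin{lem}\label{lem:curves}
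Let $V$ be a plane curve, and let $C$ be a nonspecial plane curve of degree
$d$.
\begin{enumerate}
\item[(i)] We have $\delta([j]V)=j^*\delta(V)/|\Stab(V)\cap\mu_{j^*}^2|$.
\item[(ii)] We have $|\Stab(C)|\leq d^2$. Hence $\delta([j]C)\geq j^*/d^2$.
\item[(iii)] If $[i]C$ and $[j]C$ are translates of each other, then
$i^*=j^*$.
\item[(iv)] If $[j]V$ and $[j]V'$ are translates of each other, then so are the
plane curves $V$ and $V'$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Inversion preserves $\delta$. So does $[p]$, which raises the coefficients
of the equation to the $p$-th power. For $j>0$ prime to $p$, the map $V\to[j]V$
is separable of degree $|\Stab(V)\cap\mu_j^2|$, and $z_1^j$ has degree
$j\delta(V)$ on $V$.

(ii) As $C$ is not a coset of $\Stab(C)$, there are $z,z'\in C$ with
$z/z'\notin\Stab(C)$. Then $z\Stab(C)\subset C\cap(z/z')C$, and B\'ezout's
theorem applies. Moreover $\delta(C)\geq1$.

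(iii) The order $s$ of $\Stab(C)$ is prime to $p$, and
$\Stab(C)\subset\mu_s^2$. By (i), $\delta([sj]C)=j^*\delta(C)$, and likewise
for $i$.

(iv) The inverse image of $[j]V$ under $z\mapsto z^j$ is a finite union of
translates of $V$, and it contains a translate of $V'$.
\end{proof}

\section{Torsion points on plane curves}\label{sec:main}

\subsection{Weighted heights}

We work with Laurent polynomials over $K$ in $Z=(Z_1,\ldots,Z_r)$. Except in
Lemma \ref{lem:aux} and Theorem \ref{thm:higher}, we have $r=2$. A Laurent
polynomial has {\em width} at most $B$ if, for each variable, its exponents
differ by at most $B$. This property passes to factors.

A {\em weight} is a family $w=(w_x)_{x\in X}$ of vectors of $\R^r$ such that
$w_x=0$ for $x\notin S$ and $\sum_xw_x=0$. For nonzero $F=\sum f_mZ^m$, put
$$|F|_x=\max_{f_m\neq0}\big(-\ord_xf_m+\langle m,w_x\rangle\big),\qquad
h_w(F)=\sum_{x\in X}|F|_x .$$
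By Gauss's lemma, $h_w(FG)=h_w(F)+h_w(G)$. By the product formula, $h_w$
vanishes on single terms $fZ^m$, and hence $h_w\geq0$. In particular, $h_w$
does not increase when one passes to a factor. We write $h_0$ for the height
attached to the zero weight, and we set
$$\|w\|=\max_i h_w(Z_i-1)=\max_i\sum_x\max(w_{x,i},0).$$

\begin{lem}\label{lem:bezout}
Let $F$ and $G$ be coprime nonzero Laurent polynomials in two variables, of
width at most $B$, with $F(\one)=G(\one)=0$. Then
$\|w\|\leq B\,(h_w(F)+h_w(G))$.
\end{lem}

\begin{proof}
By symmetry, it is enough to bound $h_w(Z_1-1)$. We may assume that $F$ and $G$
are polynomials divisible by neither variable. Write $F=\sum_{i\leq s}F_iZ_2^i$
and $G=\sum_{j\leq s'}G_jZ_2^j$, where $s,s'\leq B$ are the degrees in $Z_2$.
If $s=0$ or $s'=0$, then $Z_1-1$ divides $F$ or $G$, and we are done.

Otherwise, the resultant $R\in K[Z_1]$ of $F$ and $G$ is nonzero and vanishes
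at $1$. It is an integer combination of products of $s'$ of the $F_i$ and $s$
of the $G_j$, and in each product the indices add up to $ss'$. Since
$|F_i|_x\leq|F|_x-iw_{x,2}$, and similarly for $G$, we get
$$|R|_x\leq s'|F|_x+s|G|_x-ss'w_{x,2}.$$
Summing over $x$ gives $h_w(Z_1-1)\leq h_w(R)\leq s'h_w(F)+sh_w(G)$.
\end{proof}

The next lemma is the key to the paper.

\begin{lem}\label{lem:descent}
Let $H=\sum b_mZ^m$ be an irreducible Laurent polynomial in two variables, of
width at most $B$, with $b_0=1$ and $H(\one)=0$. Assume that the $b_m$ are not
all in $k$, and let $Q\geq1$ be the largest power of $p$ such that they all lie
in $K^Q$. Then
$$\|w\|\leq B\,(3h_w(H)+Q\chi).$$
\end{lem}

\begin{proof}
Suppose first that $Q=1$. Fix a nonzero differential $\varpi$ on $X$ and put
$G=\sum(db_m/\varpi)Z^m$. Then $G\neq0$, and differentiating $\sum b_m=0$ gives
$G(\one)=0$. The support of $G$ is contained in that of $H$. If $H$ divided
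$G$, a comparison of Newton polygons would show that $G$ is a scalar multiple
of $H$. This is impossible, since $G$ has no constant term. So $G$ and $H$ are
coprime.

We have $|H|_x\geq0$ for all $x$, because $b_0=1$. From
$\ord_xdb\geq\ord_xb-1$ we get
$$|G|_x-\ord_x\varpi\leq|H|_x+1 .$$
Let $x\notin S$, so that $|H|_x$ is an integer. If $|H|_x\geq1$, the right-hand
side is at most $2|H|_x$. If $|H|_x=0$, all the $db_m$ are regular at $x$, and
the left-hand side is at most $0$. Summing over $x$, we find
$h_w(G)\leq2h_w(H)+|S|+2g-2$. Lemma \ref{lem:bezout} now gives the result.

In general, put $H'=\sum b_m^{1/Q}Z^m$. It is irreducible, since raising
coefficients to the $Q$-th power would turn a factorization of $H'$ into one of
$H$. It vanishes at $\one$, and $h_{w/Q}(H')=h_w(H)/Q$. Apply the first case to
$H'$ and the weight $w/Q$, and multiply by $Q$.
\end{proof}

\subsection{Preliminaries on Stepanov's method}

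Fix a point $x_0\in X$. By Riemann--Roch, there is $t\in K$ whose only pole is
$x_0$, of order $2g+1$ or $2g+2$ and prime to $p$. Then $dt\neq0$, and $dt$ has
at most $4g+1$ zeros, counted with multiplicity. Let $S'$ consist of $S$, $x_0$
and these zeros, so that $|S'|\leq|S|+4g+2$.

The Hasse derivatives $D^{(j)}$ with respect to $t$ (see \cite{SV86}) are
defined as follows: $f\mapsto\sum_jD^{(j)}f\cdot\tau^j$ is the unique
$k$-algebra map $K\to K[[\tau]]$ that is the identity modulo $\tau$ and sends
$t$ to $t+\tau$. If $Q$ is a power of $p$ and $j<Q$, then $D^{(j)}$ is
$K^Q$-linear. If $x\notin S'$ and $f$ is regular at $x$, then so are the
$D^{(j)}f$, and their values at $x$ are the Taylor coefficients of $f$ in the
local parameter $t-t(x)$.

\begin{lem}\label{lem:hasse}
Put $\kappa=8g+4$. For all $x\in X$, $f\in K$ and $j\geq0$, we have
$\ord_xD^{(j)}f\geq\ord_xf-\kappa j$.
\end{lem}

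\begin{proof}
View the elements of $K$ as Laurent series in a local parameter $\pi$ at $x$.
Put $i_0=\ord_xt$ and $i_1=1+\ord_xdt\geq i_0$. Then
$$t(\pi(1+\theta))-t(\pi)=\sum_{i\geq1}a_i\theta^i,\qquad
\ord_xa_1=i_1,\quad\ord_xa_i\geq i_0 .$$
Set this series equal to $\tau$, and substitute $\theta=\pi^{i_1-i_0}\theta_1$
and $\tau=\pi^{2i_1-i_0}\tau_1$. Then $\tau_1$ is a power series in $\theta_1$
over $k[[\pi]]$, whose linear coefficient is a unit. Inverting it gives
$\theta\in\tau_1k[[\pi]][[\tau_1]]$. By uniqueness,
$$\sum_jD^{(j)}f\cdot\tau^j=f(\pi(1+\theta))\in\pi^{\ord_xf}\,k[[\pi]][[\tau_1]].$$
It remains to note that $2i_1-i_0\leq\kappa$. Indeed, $i_1=i_0<0$ at $x_0$,
while $i_0\geq0$ and $i_1\leq4g+2$ elsewhere.
\end{proof}

Let $W\subset(k^\times)^r$ be a closed subset of dimension at most $r-2$. By
the theory of the Hilbert polynomial, there is an integer $\omega\geq1$ such
that, for every $B$, the monomials $Z^m$ with $m\in\{0,\ldots,B\}^r$ span a
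space of functions on $W$ of dimension at most $\omega(B+1)^{r-2}$. For $r=2$
and $W=\{\one\}$, we take $\omega=1$.

\begin{lem}\label{lem:aux}
There are constants $c_1,c_2\geq1$ with the following property. Let
$B\geq2\omega$ be an integer, and put $A=c_1B^2$. For every $r$-tuple $P$ of
$S$-units, there is a nonzero $F\in K[Z]$ of width at most $B$, with
$h_0(F)\leq A$, such that either $F(P)=0$ or
$$\#\{x\in X\setminus S:\ P(x)\in W\}\leq4r\omega\,h(P)/B+\omega c_2 .$$
Moreover, $F$ can be chosen in a finite set that does not depend on $P$.
\end{lem}

\begin{proof}
Put $c_1=\kappa(|S|+4g+2)+2g+1$ and $J=\lceil B^2/(4\omega)\rceil$. Then
$J\leq B^2$ and $J\leq(B+1)^2/(4\omega)$. We look for $F=\sum\lambda_mZ^m$,
where $m$ runs through $\{0,\ldots,B\}^r$ and each $\lambda_m$ lies in the
Riemann--Roch space $L(Ax_0)$. Such an $F$ has $h_0(F)\leq A$. The space of
unknowns has dimension at least $(B+1)^r(A+1-g)>(B+1)^rA/2$ over $k$.

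For $j<J$, put $\phi_{j,m}=P^{-m}D^{(j)}(\lambda_mP^m)$. By Lemma
\ref{lem:hasse}, this function lies in $L(Ax_0+\kappa j\sum_{x\in S'}x)$, a
space of dimension at most $A+\kappa j|S'|+1\leq2A$. We impose the conditions
$$\sum_m\phi_{j,m}\otimes Z^m|_W=0\qquad(0\leq j<J).$$
They amount to at most $J\cdot2A\cdot\omega(B+1)^{r-2}\leq(B+1)^rA/2$ linear
equations over $k$. Hence there is a solution $F\neq0$.

Put $\Phi=F(P)$, so that $D^{(j)}\Phi=\sum_m\phi_{j,m}P^m$. If $x\notin S'$ and
$P(x)\in W$, then $D^{(j)}\Phi$ vanishes at $x$ for all $j<J$, which means that
$\ord_x\Phi\geq J$. On the other hand, $\Phi$ has at most $A+rBh(P)$ poles. If
$\Phi\neq0$, the number to be bounded is therefore at most
$|S'|+(A+rBh(P))/J$. This gives the inequality, with $c_2=|S|+4g+2+4c_1$.

Finally, let $Q\geq J$ be a power of $p$. The linear system depends only on the
coordinates of $P$ modulo $Q$-th powers of $S$-units. There are finitely many
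such classes, because the group of $S$-units is finitely generated modulo
$k^\times=(k^\times)^Q$.
\end{proof}

\subsection{The relation forced by many common zeros}

\begin{prop}\label{prop:relation}
There is a constant $c_3$ with the following property. Let $P$ be a pair of
$S$-units with $h=h(P)\geq1$ and $N=N(P)>c_3h^{2/3}$. Put
$B=\lceil16h/N\rceil$ and $A=c_1B^2$, so that $16\leq B\leq17h/N$.

Then either $P^m=1$ for some nonzero $m\in\Z^2\cap[-B,B]^2$, or there are a
power $Q$ of $p$ and an irreducible Laurent polynomial
$F=\sum_{m\in M}f_mZ^m$, with support $M$ and of width at most $B$, such that:
\begin{enumerate}
\item[(a)] $0\in M$, $f_0=1$, the set $M$ spans $\R^2$, and $\deg f_m\leq A$
for all $m\in M$;
\item[(b)] $F(\one)=F(P)=0$;
\item[(c)] the functions $f_mP^m$ lie in $K^Q$ and are not all constant, and
$Q\geq h/(2\chi B)$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $AB\leq17^3c_1h/c_3^3$. Take $c_3$ so large that $6AB\leq h$ and
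$N>2c_2$. Then $A\leq h/(6B)<N$, and $8h/B+c_2<N$. So Lemma \ref{lem:aux},
with $W=\{\one\}$, provides a nonzero polynomial vanishing at $P$. Let $F$ be
an irreducible factor of it that vanishes at $P$, multiplied by a unit so that
its constant term is $1$. It has width at most $B$, and
$\deg f_m\leq h_0(F)\leq A$.

Suppose that $F(\one)\neq0$. With the zero weight, we have
$-\ord_xF(\one)\leq|F|_x$ for all $x$. Since $F(\one)=\sum f_m(1-P^m)$, this
improves to $|F|_x-1$ at each of the $N$ points $x\notin S$ where $P(x)=\one$.
Summing gives $N\leq h_0(F)\leq A$, a contradiction. This proves (b).

Put $H(Z)=F(PZ)=\sum f_mP^mZ^m$. It is irreducible, and $H(\one)=0$. If $M$
lies on a line, then $H$ is a Laurent polynomial in a single monomial $Z^m$,
with $m\in[-B,B]^2$ primitive. So $H$ is a unit times $Z^m-1$. As
$H(P^{-1})=F(\one)=0$, we get $P^m=1$, which is the first alternative.

Assume now that $M$ contains two independent vectors $m$ and $m'$, so that (a)
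holds. If all the coefficients of $H$ were constant, then $P^m$ and $P^{m'}$
would have degree at most $A$. Cramer's rule would give $h\leq2AB$, which is
false. We may thus apply Lemma \ref{lem:descent} to $H$, with the weight
$w_x=\ord_xP$. For this weight, $\|w\|=h$ and $h_w(H)=h_0(F)\leq A$. We obtain
$h\leq3AB+QB\chi\leq h/2+QB\chi$, which proves (c).
\end{proof}

\begin{lem}\label{lem:linear}
In the second case of Proposition \ref{prop:relation}, assume that
$m\mapsto\dv f_m$ is the restriction to $M$ of a linear map
$\mathcal{D}:\Q^2\to\mathrm{Div}(X)\otimes\Q$. Then there are independent
vectors $e_1,e_2\in\Z^2\cap[-2B,2B]^2$, a pair $y\in(K^\times)^2$ and a plane
curve $\Gamma$ with the following properties, where
$\psi(z)=(z^{e_1},z^{e_2})$:
\begin{enumerate}
\item[(i)] $\dv y_i=\mathcal{D}(e_i)$ and $h(y)\leq2A$;
\item[(ii)] both $y$ and $y'=y\,\psi(P)$ are $K$-points of $\Gamma$;
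\item[(iii)] $y'$ is nonconstant, and its coordinates lie in $K^Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda$ be the lattice generated by $M$, and let $m,m'\in M$ be
independent. Then $\Lambda$ has a basis $e_1,e_2$ contained in the
parallelogram $[0,1]m+[0,1]m'$. The divisors $\mathcal{D}(e_i)$ are principal,
being integer combinations of the divisors of the coefficients of $F$. This
defines $y$, and (i) follows from the choice of the basis.

For $ie_1+je_2\in M$, the corresponding coefficient of $F$ is a constant times
$y_1^iy_2^j$. Hence $F(Z)=F_0(y\,\psi(Z))$ for a Laurent polynomial $F_0$ over
$k$, which is irreducible because $F$ is. Let $\Gamma$ be its zero set. Then
(ii) is a restatement of (b). Up to constants, the coordinates of $y'$ and the
coefficients of $F(PZ)$ generate the same multiplicative group, so (iii)
follows from (c).
\end{proof}

\subsection{Statement and proof of the main theorem}

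\begin{thm}\label{thm:main}
For every $d$ there is a constant $c$, independent of $k$ and $p$, with the
following property. Let $C$ be a nonspecial plane curve of degree $d$, and let
$n$ be prime to $p$. Assume that $\#C[n]>cn^{3/4}$, or that $n<p$ and
$\#C[n]>cn^{2/3}$.

Then there are a power $q>1$ of $p$, a sign $\eps=\pm1$ and coprime positive
integers $\alpha,\gamma$ such that
$$\gamma n=\alpha(q-\eps),\qquad\alpha\gamma\leq\frac{cn}{\#C[n]},$$
and such that $[q]C$ is a translate of $[\eps]C$.
\end{thm}

\begin{rem}\label{rem:rho}
In this situation $s=\gcd(n,q-\eps)$ satisfies $n=\alpha s$ and
$q-\eps=\gamma s$. Thus
$$\#C[n]\leq\frac{cn}{\alpha\gamma}=\frac{cs^2}{q-\eps}\leq2c\,\rho_\eps(n).$$
It follows that, for every $n$ prime to $p$,
$$\#C[n]\ll_d n^{3/4}+\rho_1(n)+\rho_{-1}(n).$$
The last term may be omitted if $[-1]C$ is not a translate of any $[q]C$.
\end{rem}

\begin{rem}
Since $\rho_\eps(n)\leq n^2/p$, the case $n<p$ contains the bound
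$O(n^{2/3}+n^2/p)$ of \cite{CZ13}, up to the value of the constant. It also
shows that the term $n^2/p$ is needed only for particular $n$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be the smooth projective model of $C$, let $z\in(K^\times)^2$ be the
pair of coordinate functions, and let $S$ be the set of their zeros and poles.
Then $g\leq d^2$, $|S|\leq3d$ and $1\leq h(z)\leq d$. Since $C$ is not special,
no $z^m$ with $m\neq0$ is constant. Equivalently, the vectors $\nu_x=\ord_xz$
span $\R^2$.

Put $P=z^n$. Then $n\leq h(P)\leq dn$ and $N(P)\geq\#C[n]$. If $c$ is large,
Proposition \ref{prop:relation} applies, and its first alternative is excluded.
We keep its notation. We have $B\leq17dn/\#C[n]$, and we claim that, for $c$
large enough in terms of $d$,
\begin{equation}\label{eq:small}
4dAB<\min(n,Q).
\end{equation}
Under the first hypothesis, $B\leq17dn^{1/4}/c$, and so
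$4dAB=4dc_1B^3<n/(2\chi B)\leq\min(n,Q)$. Under the second, $B\leq17dn^{1/3}/c$,
and so $4dAB<n$. Moreover $Q\geq N(P)/(34\chi)>1$, whence $Q\geq p>n$. This
proves the claim.

\smallskip

{\em The divisors of the coefficients.} Consider the lattice
$$L=\{(l,r)\in\Z^2:\ r\equiv nl\pmod Q\},$$
of index $Q$ in $\Z^2$. By (c), it contains the vectors
$$(\langle m,\nu_x\rangle,\ -\ord_xf_m)\qquad(m\in M,\ x\in X).$$
Their coordinates are bounded in absolute value by $2dB$ and $A$ respectively.
The determinant of two of them is a multiple of $Q$, and it is at most $4dAB$
in absolute value. By \eqref{eq:small} it vanishes, so all these vectors lie on
one line through the origin. Their first coordinates are not all zero. Let
$(l_0,r_0)$ generate the intersection of $L$ with this line, with $l_0>0$. Then
$l_0\leq2dB$ and $|r_0|\leq A$, and for all $m\in M$ and $x\in X$ we have
\begin{equation}\label{eq:div}
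l_0\mid\langle m,\nu_x\rangle,\qquad l_0\dv f_m=-r_0\dv z^m .
\end{equation}

Write $l_0n-r_0=Q\sigma$ with $\sigma\in\Z$. Since $n>2A$, we have
$Q\sigma>|r_0|$. Next, $r_0\neq0$: otherwise $Q$ would divide $l_0$, whereas
$l_0<Q$. Finally, $l_0$ and $\sigma$ are coprime. Indeed, a common prime factor
$\ell$ would divide $r_0$, and $(l_0,r_0)/\ell$ would lie in $L$.

\smallskip

{\em The shape of $n$.} By \eqref{eq:div}, Lemma \ref{lem:linear} applies, with
$\mathcal{D}(m)=-(r_0/l_0)\dv z^m$. Up to constant factors, it gives
$$y^{l_0}=\psi(z)^{-r_0},\qquad
(y')^{l_0}=\psi(z)^{l_0n-r_0}=\psi(z)^{Q\sigma}.$$
Both $y$ and $y'$ are nonconstant, so each has dense image in $\Gamma$. Hence
$\psi([-r_0]C)$ and $\psi([Q\sigma]C)$ are both translates of $[l_0]\Gamma$.
Composing with the isogeny given by the adjugate matrix of $\psi$, and using
Lemma \ref{lem:curves}(iv), we see that $[-r_0]C$ and $[Q\sigma]C$ are
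translates of each other.

By Lemma \ref{lem:curves}(iii), we have $r_0^*=\sigma^*$. Call this number
$\alpha$. As $Q\sigma>|r_0|$, we can write
$$-r_0=\eps p^i\alpha,\qquad Q\sigma=qp^i\alpha,$$
where $\eps=\pm1$, $i\geq0$, and $q>1$ is a power of $p$. Then
$l_0n=p^i\alpha(q-\eps)$. Since $p\nmid n$, the number $\gamma=l_0/p^i$ is an
integer. It is prime to $\alpha$, which divides $\sigma$, and we have
$\gamma n=\alpha(q-\eps)$. By Lemma \ref{lem:curves}(iv) again, $[q]C$ is a
translate of $[\eps]C$.

\smallskip

{\em The size of $\alpha\gamma$.} Choose two independent vectors among the
$\nu_x$, and let $\Delta$ be their determinant, so that $0<|\Delta|\leq2d^2$.
By \eqref{eq:div}, we have $\Delta M\subset l_0\Z^2$. Thus $M\subset l_1\Z^2$,
where $l_1=l_0/\gcd(l_0,\Delta)$.

Over an algebraic closure of $K$, choose a pair $\zeta$ with $\zeta^{l_0}=z$.
By \eqref{eq:div}, each $f_m$ is a nonzero constant times $\zeta^{-r_0m}$. The
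equation $F(\one)=0$ therefore says that $\zeta^{-r_0l_1}$ is a zero of a
nonzero Laurent polynomial over $k$ with support $M/l_1$. So this pair is the
generic point of a plane curve $V$ with $\delta(V)\leq B/l_1$. Since
$[l_0/l_1]V=[-r_0]C$, parts (i) and (ii) of Lemma \ref{lem:curves} give
$$\frac{\alpha}{d^2}\leq\delta([-r_0]C)\leq\frac{l_0}{l_1}\cdot\frac{B}{l_1}
\leq\frac{4d^4B}{l_0}.$$
Hence $\alpha\gamma\leq\alpha l_0\leq4d^6B\leq68d^7n/\#C[n]$.
\end{proof}

We can now answer the question of the introduction. Over a finite field,
independence modulo constants is the same as multiplicative independence.

\begin{coro}\label{cor:poly}
Let $a,b\in k[T]$ be multiplicatively independent modulo $k^\times$, of degree
at most $d$. For all $n$ prime to $p$,
$$\deg\gcd(a^n-1,b^n-1)\ll_d n^{3/4}+\rho_1(n).$$
If the left-hand side is at least $\eta n$, where $\eta>0$, and if $n$ is large
in terms of $d$ and $\eta$, then $n=\alpha(q-1)/\gamma$ for a power $q$ of $p$
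and positive integers $\alpha,\gamma$ with $\alpha\gamma\ll_d1/\eta$.
\end{coro}

\begin{proof}
The pair $(a,b)$ parametrizes a nonspecial plane curve $C$ of degree at most
$d$. Since $a^n-1=\prod_{\xi\in\mu_n}(a-\xi)$, each point of $C[n]$ contributes
at most $d$ to the degree of the gcd. By Theorem \ref{thm:main} and Remark
\ref{rem:rho}, it remains to exclude $\eps=-1$.

On the smooth projective model of $C$, there is exactly one point at which some
coordinate has a pole. The same is true for any translate of $[q]C$. If it were
true for $[-1]C$, then the coordinates of $C$ would also vanish at only one
point. Their divisors would be supported on the same two points, and hence
proportional. This contradicts the independence of $a$ and $b$.
\end{proof}

\section{Exact main terms and the game Lights Out}\label{sec:exact}

We turn the upper bound into an asymptotic formula, under hypotheses that are
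easy to check.

\begin{thm}\label{thm:exact}
Let $C$ be a plane curve of degree $d$, defined over $\F_p$, with trivial
stabilizer. Assume that its inverse image $C_\ell$ under $z\mapsto z^\ell$ is
irreducible for every $\ell\geq1$ prime to $p$. Assume also that either
$[-1]C=C$, in which case we put $E=\{1,-1\}$, or $[-1]C$ is not a translate of
$C$, in which case we put $E=\{1\}$. Then, for $n$ prime to $p$,
$$\#C[n]=\max_{\eps\in E}\rho_\eps(n)+O_d(n^{3/4}).$$
\end{thm}

\begin{proof}
Let $q>1$ be a power of $p$, let $\eps\in E$, and write $q-\eps=\ell s$. The
points of $C_\ell$ with $z^q=z^\eps$ are the $\F_q$-points of $C_\ell$ if
$\eps=1$, and of its twist by inversion if $\eps=-1$. This curve is
geometrically irreducible, and $C_\ell$ has degree at most $\ell d$. By Weil's
bound, there are $q+O_d(\ell^2\sqrt q)$ such points. They form the inverse
image of $C[s]$ under $z\mapsto z^\ell$, whose fibers have $\ell^2$ elements.
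Hence
\begin{equation}\label{eq:weil}
\#C[s]=s^2/q+O_d(\sqrt q).
\end{equation}

For the lower bound, take $s=\gcd(n,q-\eps)$, so that $C[s]\subset C[n]$. If
$q\leq n^{3/2}$, use \eqref{eq:weil}. Otherwise $s^2/q\leq n^{1/2}$, and there
is nothing to prove.

For the upper bound, we may assume that $\#C[n]>cn^{3/4}$. The curve $C$ is
nonspecial, since its stabilizer is trivial. Theorem \ref{thm:main} gives
$\gamma n=\alpha(q-\eps)$ with $\alpha\gamma\leq n^{1/4}$, so that
$q\ll n^{5/4}$. As $[q]C=C$, we have $\eps\in E$. For $z\in C[n]$, the point
$\xi=z^{q-\eps}$ lies in $\mu_\alpha^2$, and both $z^\eps$ and
$\xi z^\eps=z^q$ lie on $C$. For each $\xi\neq\one$, this leaves at most $d^2$
possibilities for $z$, by B\'ezout's theorem. So all but $d^2\alpha^2$ points
of $C[n]$ lie in $C[s]$, where $s=\gcd(n,q-\eps)$. We conclude by
\eqref{eq:weil}.
\end{proof}

The line $z_1+z_2=1$ satisfies the hypotheses, with $E=\{1\}$. Hence the term
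$\rho_1(n)$ in Corollary \ref{cor:poly} is attained for $a=T$ and $b=1-T$.

\medskip

In Lights Out, also called the $\sigma^+$-game, pressing a square of a board
switches its light and those of the squares sharing an edge with it. The
{\em nullity} of the board is the dimension over $\F_2$ of the space of sets of
presses that have no effect. We denote by $\lambda(n)$ the nullity of the
$(n-1)\times(n-1)$ board. Its study through the curve below goes back at least
to \cite{HMP04}.

\begin{coro}
Let $p=2$. For odd $n$,
$$\lambda(n)=\tfrac12\max\big(\rho_1(n),\rho_{-1}(n)\big)+O(n^{3/4}).$$
As $n$ runs through the odd integers, the limit points of the sequence
$\lambda(n)/n$ are exactly $0$ and the numbers $1/(2j)$ with $j\geq1$ odd.
\end{coro}

\begin{proof}
Let $U_n\in\F_2[T]$ be the Chebyshev polynomial of degree $n-1$ determined by
$U_n(\xi+\xi^{-1})=(\xi^n+\xi^{-n})/(\xi+\xi^{-1})$. The space of
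configurations is $\F_2[T]/U_n\otimes\F_2[T']/U_n$, on which the game acts as
multiplication by $1+T+T'$; see \cite[Section 2]{FM09}. This gives Sutner's
formula $\lambda(n)=\deg\gcd(U_n(T),U_n(T+1))$ \cite{Su00}. For odd $n$, the
roots of $U_n$ are the $\xi+\xi^{-1}$ with $\xi\in\mu_n\setminus\{1\}$, and
each is a double root. Hence $\lambda(n)=\frac12\#C[n]+O(1)$, where
$$C:\quad z_1+z_1^{-1}+z_2+z_2^{-1}=1 .$$

This curve is irreducible. Otherwise its equation would have a solution
$z_2\in k(z_1)$, and comparing poles would force $z_2$ to be a constant times
$z_1^{\pm1}$, which is impossible. It has trivial stabilizer, and $[-1]C=C$.
Its closure is smooth at $(0,0)$, where the coordinates have orders $(1,1)$. By
symmetry, there is also a point where they have orders $(1,-1)$. So, for odd
$\ell$, the function $z^m$ is an $\ell$-th power only if $m\in\ell\Z^2$. By
Kummer theory, $C_\ell$ is irreducible. Theorem \ref{thm:exact} now gives the
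formula.

Given $q$ and $\eps$, put $s=\gcd(n,q-\eps)$, $\alpha=n/s$ and
$\gamma=(q-\eps)/s$. The numbers $\alpha$ and $\gamma$ are odd, and
$s^2/(qn)=(1-\eps/q)/(\alpha\gamma)$. If this ratio stays away from $0$ as
$n\to\infty$, then $\alpha\gamma$ is bounded and $q\to\infty$. So every nonzero
limit point has the stated form.

Conversely, fix an odd $j$ and let $n=j(2^e-1)$ with $e\to\infty$. The pair
$(q,\eps)=(2^e,1)$ gives the ratio $1/j+o(1)$. For any pair giving at least as
much, $\alpha\gamma$ is bounded, $q\to\infty$, and
$$j\gamma2^e-\alpha q=j\gamma-\alpha\eps .$$
The left-hand side is divisible by $\min(2^e,q)$ and the right-hand side is
bounded. So both vanish for large $e$, which forces $(q,\eps)=(2^e,1)$. Thus
$1/(2j)$ is a limit point. So is $0$, because the set of limit points is
closed.
\end{proof}

\section{Arbitrary $S$-units}\label{sec:units}

We return to a general curve $X$. For a pair $P=(u,v)$ of $S$-units, the degree
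of the gcd of $u-1$ and $v-1$ outside $S$ is
$$G(P)=\sum_{x\notin S}\min\big(\ord_x(u-1),\ord_x(v-1)\big).$$
Since $G(P^p)=pG(P)$, it is enough to consider the case where $u$ and $v$ are
not both $p$-th powers.

\begin{thm}\label{thm:units}
There is a constant $c$, depending only on $g$ and $|S|$, with the following
property. Let $P$ be a pair of $S$-units that are not both $p$-th powers.
Assume that $G(P)>c\,h(P)^{4/5}$, and put $\beta=h(P)/G(P)$. Then one of the
following holds.
\begin{enumerate}
\item[(i)] We have $P^m=1$ for a nonzero $m\in\Z^2$ whose entries are at most
$c\beta$ in absolute value.
\item[(ii)] There are an isogeny $\psi$ of $(k^\times)^2$, a power $q$ of $p$,
and nonconstant pairs $y_0,y$ of $S$-units such that
$$\psi(P)=y_0^q/y,$$
and such that $y_0^q$ and $y$ parametrize the same plane curve. The entries of
the matrix of $\psi$ are at most $c\beta$ in absolute value, and
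$h(y_0),h(y)\leq c\beta^2$.
\end{enumerate}
\end{thm}

Silverman's basic example is the case where $\psi$ is the identity and
$y_0=y=(a,b)$. There are finitely many $S$-units of bounded degree modulo
constants. So, for fixed $X$, $S$ and $\eta>0$, the theorem places the pairs of
large height with $G(P)\geq\eta h(P)$, that are not $p$-th powers, in finitely
many subgroups and, up to constants, finitely many families indexed by $q$.

\begin{proof}
We may assume that $du\neq0$. At a point $x\notin S$ where $u(x)=1$, we have
$\ord_x(u-1)-1\leq\ord_x(du/u)$. The differential $du/u$ has at most
$2g-2+|S|$ zeros, so $N(P)\geq G(P)-\chi\geq G(P)/2$ if $c$ is large.
Proposition \ref{prop:relation} applies, with $B\leq34\beta\leq34h^{1/5}/c$.
Its first alternative is (i). In the second, we have
$6AB^2<h/(2\chi B)\leq Q$ if $c$ is large.

Fix $x\in X$. By (c), the vectors $(m,\ord_xf_m)$, for $m\in M$, lie in the
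lattice
$$\{(m,l)\in\Z^2\times\Z:\ l+\langle m,\ord_xP\rangle\equiv0\pmod Q\},$$
of index $Q$. The determinant of three of them is at most $6AB^2$ in absolute
value, and hence is zero. As $M$ spans $\R^2$, it follows that $\ord_xf_m$ is a
linear function of $m$. If $x\notin S$, this function is zero on $M$, since its
values are divisible by $Q$ and bounded by $A<Q$.

Lemma \ref{lem:linear} therefore provides $\psi$, $\Gamma$ and pairs $y,y'$ of
$S$-units. Put $q=Q$ and write $y'=y_0^q$. We have $h(y)\leq2A\ll\beta^2$ and
$$h(y_0)\leq(2A+4Bh)/Q\ll B^2\ll\beta^2 .$$
It remains to see that $y$ is nonconstant. Otherwise all the $f_m$ are
constant, and $P^m\in K^Q$ for $m\in M$. Then $u^\Delta\in K^Q$ for the
determinant $\Delta$ of two independent elements of $M$. As
$0<|\Delta|\leq2B^2<Q$, this makes $u$ a $p$-th power, a contradiction.
\end{proof}

We end with a statement valid in every dimension, in which the exceptional set
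is not described. It is an analogue in characteristic $p$, for points counted
without multiplicity, of the gcd inequalities of Levin \cite{Le19} over number
fields and of Guo, Sun and Wang \cite{GSW20} over function fields of
characteristic zero.

\begin{thm}\label{thm:higher}
Let $W\subset(k^\times)^r$ be closed of codimension at least $2$. There is a
constant $c$ such that, for every $\eta>0$, there is a nonzero polynomial
$F\in K[Z_1,\ldots,Z_r]$ with the following property. Every $r$-tuple $P$ of
$S$-units with $F(P)\neq0$ satisfies
$$\#\{x\in X\setminus S:\ P(x)\in W\}\leq\eta\,h(P)+c .$$
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:aux} with $B\geq\max(2\omega,4r\omega/\eta)$, and let $F$
be the product of the finitely many polynomials that it provides.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR04} N. Ailon and Z. Rudnick, \emph{Torsion points on curves and
common divisors of $a^k-1$ and $b^k-1$}, Acta Arith. \textbf{113} (2004),
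31--38.

\bibitem{BCZ03} Y. Bugeaud, P. Corvaja and U. Zannier, \emph{An upper bound for
the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. \textbf{243} (2003), 79--84.

\bibitem{CCS26} A. Cochrane, T. Cochrane and C. Spencer, \emph{Stepanov's
method and uniform sumset estimates in arbitrary finite fields},
arXiv:2611.28533.

\bibitem{CZ13} P. Corvaja and U. Zannier, \emph{Greatest common divisors of
$u-1$, $v-1$ in positive characteristic and rational points on curves over
finite fields}, J. Eur. Math. Soc. \textbf{15} (2013), 1927--1942.

\bibitem{FM09} M. Florence and F. Meunier, \emph{Completely symmetric
configurations for $\sigma$-games on grid graphs}, arXiv:0903.0339.

\bibitem{GV88} A. Garc\'{\i}a and J. F. Voloch, \emph{Fermat curves over finite
fields}, J. Number Theory \textbf{30} (1988), 345--356.

\bibitem{GHT17} D. Ghioca, L.-C. Hsia and T. J. Tucker, \emph{On a variant of
the Ailon--Rudnick theorem in finite characteristic}, New York J. Math.
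\textbf{23} (2017), 213--225.

\bibitem{GSW20} J. Guo, C.-L. Sun and J. T.-Y. Wang, \emph{On Pisot's $d$-th
root conjecture for function fields and related GCD estimates},
arXiv:2010.01896.

\bibitem{HBK00} D. R. Heath-Brown and S. Konyagin, \emph{New bounds for Gauss
sums derived from $k$th powers, and for Heilbronn's exponential sum}, Q. J.
Math. \textbf{51} (2000), 221--235.

\bibitem{HMP04} M. Hunziker, A. Machiavelo and J. Park, \emph{Chebyshev
polynomials over finite fields and reversibility of $\sigma$-automata on square
grids}, Theoret. Comput. Sci. \textbf{320} (2004), 465--483.

\bibitem{Le19} A. Levin, \emph{Greatest common divisors and Vojta's conjecture
for blowups of algebraic tori}, Invent. Math. \textbf{215} (2019), 493--533.

\bibitem{Si04} J. H. Silverman, \emph{Common divisors of $a^n-1$ and $b^n-1$
over function fields}, New York J. Math. \textbf{10} (2004), 37--43.

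\bibitem{SV86} K.-O. St\"ohr and J. F. Voloch, \emph{Weierstrass points and
curves over finite fields}, Proc. London Math. Soc. (3) \textbf{52} (1986),
1--19.

\bibitem{Su00} K. Sutner, \emph{$\sigma$-automata and Chebyshev-polynomials},
Theoret. Comput. Sci. \textbf{230} (2000), 49--73.

\bibitem{Vo98} J. F. Voloch, \emph{The equation $ax+by=1$ in characteristic
$p$}, J. Number Theory \textbf{73} (1998), 195--200.

\bibitem{Zh15} D. Zhelezov, \emph{On additive shifts of multiplicative
almost-subgroups in finite fields}, preprint, 2015.

\end{thebibliography}

\end{document}
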